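\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{introth}{Theorem}
\renewcommand{\theintroth}{\Alph{introth}}
\theoremstyle{remark}
\newtheorem{example}[subsubsection]{Example}
\newcommand{\ES}{\mathscr{S}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\depth}{depth}

\title[Truncation levels of Newton strata and central leaves]{Truncation levels of Newton strata and central leaves in good reductions of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

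\begin{document}
\begin{abstract}
For every Newton stratum in a good reduction of a Shimura variety, we determine the least $m$ for which it is a union of level $m$ strata. Away from small primes, we also determine the least $m$ for which all its central leaves are level $m$ strata. In the abelian type case only $p=2$ is excluded. Both answers are closed formulas in the root datum. They extend the comparison of stratifications known for fully Hodge-Newton decomposable data to arbitrary data, and they extend the optimal bounds of Lau, Nicole and Vasiu for $p$-divisible groups to all unramified groups and all cocharacters.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The special fiber of a Shimura variety at a hyperspecial prime carries Newton strata, Ekedahl-Oort strata and central leaves. Shen and Zhang \cite{SZ} constructed them for all data of abelian type and compared them in their Theorem D. The strongest part of that theorem concerns fully Hodge-Newton decomposable data, where the Ekedahl-Oort type determines the Newton point and, away from the basic locus, the central leaf. Such data form a short list. In this paper we find, for every datum and every Newton stratum, exactly how much torsion is needed in place of the Ekedahl-Oort type.\\

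Let $\ES_0$ be the special fiber over $k=\overline{\mathbb{F}}_p$ of the integral canonical model of a Shimura variety at a hyperspecial prime $p$. We assume that the datum is of abelian type, or that it is arbitrary and $p$ is sufficiently large in the sense of \cite{MY}. Let $G/\Z_p$ be the reductive model of the \emph{adjoint} group and $\mu$ the dominant Hodge cocharacter. Put $K=G(W(k))$, and let $K_m$ be the kernel of reduction modulo $p^m$, where $m\geq1$ throughout.

A point $x\in\ES_0(k)$ gives an element $b_x\in K\mu(p)K$ up to $\sigma$-conjugation by $K$, and this class defines the central leaf of $x$. Two points $x,x'$ lie in the same \emph{level $m$ stratum} if $b_{x'}$ is $K$-$\sigma$-conjugate to an element of $K_mb_x$ (cf. \cite{Va2,Zh}). The level $1$ strata are the Ekedahl-Oort strata. In the Siegel case, level $m$ records the polarized $p^m$-torsion.

Choose a simple root $\alpha_1,\dots,\alpha_r$ in each Frobenius orbit, and let $\omega_i$ be the sum of the fundamental weights over the orbit of $\alpha_i$. For $[b]\in B(G,\mu)$ with Newton point $\nu$, set
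\[c_i(b)=\la\omega_i,\mu-\nu\ra,\qquad c(b)=\max_i c_i(b).\]
We call $i$ a \emph{break} of $\nu$ if $\la\alpha_i,\nu\ra>0$. In that case $c_i(b)$ is an integer (\cite{CFS} Corollary 4.3). Our first result holds for every $p$.

\begin{introth}\label{A}
The closure of the Newton stratum $\ES_0^b$ is a union of level $m$ strata if and only if $m\geq c(b)$. The stratum $\ES_0^b$ itself is a union of level $m$ strata if and only if $m\geq c(b)$ and $m>c_i(b)$ for every break $i$.
\end{introth}

For $p$-divisible groups without additional structure, the optimal uniform bound was conjectured by Traverso and proved by Nicole and Vasiu \cite{NV2}, who also treated principal polarizations. The optimal bound for each Newton polygon is due to Lau, Nicole and Vasiu \cite{LNV}. Bounds for supersingular unitary $p$-divisible groups are given in \cite{ABF}. For general groups, G\"ortz, He and Nie \cite{GHN} decided when $m=1$ works for all $[b]$ at once.\\

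For central leaves we need the following condition.
\begin{itemize}
\item[$(*)$] $p>2$; moreover $p>3$ if $G$ has a factor of type $G_2,F_4,E_6,E_7$ or triality $D_4$, and $p>5$ if it has a factor of type $E_8$.
\end{itemize}
For data of abelian type, $(*)$ just says $p>2$.

\begin{introth}\label{B}
Assume $(*)$. Every central leaf in $\ES_0^b$ is a level $m$ stratum if and only if $m\geq\lfloor 2c(b)\rfloor$.
\end{introth}

Vasiu \cite{Va1} proved that some $m$ works. For $\mathrm{GL}_n$ and minuscule $\mu$, the bound $\lfloor2c(b)\rfloor$ and its optimality are the corrected form of Traverso's truncation conjecture, proved in \cite{LNV}. The supersingular Siegel case is in \cite{NV1}. We know of no earlier optimal bound for general groups. We do not decide whether $(*)$ can be dropped.\\

Following \cite{SV}, put $\depth(G,\mu)=\max_i\la\omega_i,\mu\ra$.

\begin{introth}\label{C}
\begin{enumerate}
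\item The level $m$ stratification refines the Newton stratification if and only if $m\geq\depth(G,\mu)$.
\item Assume $(*)$. The level $m$ strata are the central leaves if and only if $m\geq\lfloor2\depth(G,\mu)\rfloor$.
\end{enumerate}
\end{introth}

By \cite{GHN}, being fully Hodge-Newton decomposable means $\depth(G,\mu)\leq1$. So the case $m=1$ of (1) contains Theorem D(4)(a) of \cite{SZ}. If in addition $G$ is simple over $\Q_p$ and $[b]$ is not basic, then $c(b)<1$, and Theorem \ref{B} gives back the description of leaves in Theorem D(4)(b). The local statements behind our theorems hold for all unramified adjoint $G$ and all dominant $\mu$, minuscule or not.\\

The proofs go as follows. The key to Theorem \ref{A} is a version of Mazur's inequality at positive level, for arbitrary points of the Bruhat-Tits building. We take an extremal counterexample and improve it by solving a linear program in one apartment. For Theorem \ref{B} we pass to the Lie algebra, where the quantity to be bounded is Vasiu's level torsion \cite{Va3}. The positive level inequality shows that certain bidiscs stay inside an open Bruhat cell. A Cauchy estimate on these bidiscs, obtained from Steinberg's presentation of split groups, then produces the factor $2$. Both lower bounds come from a Steinberg cross-section.

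Section 1 collects facts about buildings. Sections 2 and 3 prove the local results on Newton strata and on central leaves. Section 4 deduces the theorems above and gives examples.

\section{Group theoretic preparations}

\subsection{Buildings and Newton points}\label{setting}
Let $E/\Q_p$ be finite and let $k$ be any algebraically closed field containing its residue field. Let $L$ be the complete unramified extension of $E$ with residue field $k$, with Frobenius $\sigma$ and $\val(p)=1$. Let $G$ be an adjoint reductive group over $O_E$, with Borel pair $T\subset B$, Weyl group $W$, root homomorphisms $x_\alpha$ over $O_L$, and $V=X_*(T)\otimes\mathbb{R}$. Define $\alpha_i$, $\omega_i$ and breaks as in the introduction.

For $\sigma$-invariant $\lambda,\lambda'\in V$, the relation $\lambda'\leq\lambda$ means $\la\omega_i,\lambda-\lambda'\ra\geq0$ for all $i$. If both are dominant and $\lambda'\leq\lambda$, then
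\begin{equation}\label{breaks}
\la\omega_i,\lambda-\lambda'\ra=0\text{ for all breaks $i$ of $\lambda$}\quad\Longrightarrow\quad\lambda'=\lambda.
\end{equation}
Indeed $\lambda-\lambda'$ is then orthogonal to $\lambda$, so $|\lambda-\lambda'|^2=-(\lambda-\lambda',\lambda')\leq0$.

Let $\mathcal{B}$ be the building of $G(L)$; see \cite{KP} for the facts we use. We identify the apartment of $T$ with $V$, so that $\lambda(p)$ translates by $\lambda$ and the origin $o$ has stabilizer $G(O_L)$. Write $d(x,x')\in V$ for the dominant relative position. At $x\in V$, the element $x_\alpha(a)$ has \emph{depth} $\val(a)-\la\alpha,x\ra$. The Moy-Prasad groups are denoted by $G_{x,s}\supset G_{x,s+}$. For $s>0$ and $x\in V$, each element of $G_{x,s}$ is a product of root elements of depth $\geq s$ and an element of $T_s$, and $T_s$ does not depend on $x$.

A \emph{Frobenius} is an element $F=b\sigma$ with $b\in G(L)$. It acts on $\mathcal{B}$, and on $G(L)$ by $F(g)=FgF^{-1}$. Its Newton point satisfies
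\begin{equation}\label{drift}
d(x,F^nx)=n\,\nu(F)+O(1).
\end{equation}
For a dominant character $\chi$, let $R_\chi$ be the irreducible representation with lowest weight $-\chi$. An admissible lattice defines norms $\|\cdot\|_x$ on $R_\chi$ with $\|ge\|_{gx}=\|e\|_x$. For $x\in V$ they are given on weight components by $\|\sum e_\xi\|_x=\max|e_\xi|\,p^{\la\xi,x\ra}$. If $\sigma\chi=\chi$, then $F$ acts on $R_\chi$ and
\[\|F\|_x=p^{\la\chi,d(x,Fx)\ra},\qquad \lim\|F^n\|_x^{1/n}=p^{\la\chi,\nu(F)\ra}.\]
This gives Mazur's inequality $\la\omega_i,\nu(F)\ra\leq\la\omega_i,d(x,Fx)\ra$ for every $x\in\mathcal{B}$.

\subsection{Two normal forms}
Both lemmas below are variants of well-known statements.

\begin{lemma}\label{zip}
Every pair $(x,F)$ is $G(L)$-conjugate to one with $x\in V$ and $F\in G_{x,0+}F_1$, where $F_1$ is a Frobenius preserving $V$.
\end{lemma}
\begin{proof}
By the Bruhat decomposition we may assume that $x\in V$ and $F=gF_0$, with $g\in G_{x,0}$ and $F_0V=V$. Let $\overline G=G_{x,0}/G_{x,0+}$. Conjugation by $e\in G_{x,0}\cap G_{F_0^{-1}x,0}$ replaces $g$ by $egF_0(e)^{-1}$.

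Looking at root groups, we see that the pairs $(\bar e,\overline{F_0(e)})$ form the zip group of an algebraic zip datum. Its two parabolic subgroups of $\overline G$ are given by the directions from $x$ to $F_0^{-1}x$ and to $F_0x$. The isogeny between their Levi quotients is induced by $F_0$, so it preserves $\overline T$ and has zero differential. For such a datum, every orbit of the zip group on $\overline G$ meets the normalizer of $\overline T$ (\cite{PWZ} section 7). The lemma follows.
\end{proof}

For $\nu$ dominant and $\sigma$-invariant, let $M$ be its centralizer. Let $U$ and $U^-$ be the unipotent groups generated by the root groups with $\la\alpha,\nu\ra>0$ and $\la\alpha,\nu\ra<0$ respectively.

\begin{lemma}\label{contract}
Let $F_M\in M(L)\sigma$ and $y\in V$ satisfy $F_My=y+\nu$. Let $s\geq0$, and let $u,z,u^-\in G_{y,s}$ lie in $U,M,U^-$ respectively. Then $uzu^-F_M=h(zF_M)h^{-1}$ for some $h\in uG_{y,s+}$.
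\end{lemma}
\begin{proof}
Put $F'=zF_M$. Then $F'$ maps $U\cap G_{y,s}$ into $G_{y,s+}$, and $F'^{-1}$ maps $U^-\cap G_{y,s}$ into $G_{y,s+}$. Conjugating first by $u^{-1}$ and then by $F'^{-1}(zu^-z^{-1})$, we reach an element of $G_{y,s+}F'$. Now repeat at the next jump of the filtration, using the Iwahori factorization. From here on the Levi factor can be removed by Lang's theorem for $M\cap G_{y,s+}$. The conjugating elements converge.
\end{proof}

\section{Newton stratifications}

\subsection{Mazur's inequality at positive level}
Fix a dominant $\sigma$-invariant $\lambda\in V$ and put
\[c(x,F)=\max\{0,\ \la\omega_i,d(x,Fx)-\lambda\ra : 1\leq i\leq r\}.\]

\begin{theorem}\label{mazur}
If $\nu(F)\leq\lambda$ and $g\in G_{x,c(x,F)}$, then $\nu(gF)\leq\lambda$.
\end{theorem}
\begin{proof}
Suppose there are counterexamples $(x,F,g)$. Since $g$ fixes $x$, we have $d(x,gFx)=d(x,Fx)$. So by Mazur's inequality each counterexample has $c(x,F)>0$.

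\emph{Step 1: some counterexample minimizes $c(x,F)$.} Take a minimizing sequence $(x_n,F_n,g_n)$. After conjugation, the $x_n$ lie in the closed base alcove. The $d(x_n,F_nx_n)$ are bounded, so we may assume that all $F_n$ lie in one Iwahori double coset and that $x_n\to x$. On the closed alcove, $c(\,\cdot\,,F_n)$ is then a continuous function independent of $n$. As the value group is discrete, $G_{x_n,c(x_n,F_n)}\subset G_{x,c(x,F_n)}$ for large $n$. Thus $(x,F_n,g_n)$ attains the infimum, which we call $c>0$.

\emph{Step 2: reduction to an apartment.} Let $(x,F,g)$ be a minimizer in the form of Lemma \ref{zip}. Factor $g$ into root elements and a torus element of $G_{x,c}$, and multiply $F$ by these factors one at a time. All partial products lie in $G_{x,0+}F_1$. Passing to the first step at which the inequality fails, we may assume that $g$ lies in the root group of a root $\alpha$, or in $T$. In the latter case put $\alpha=0$.

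Let $\theta\in W\sigma$ be the linear part of $F_1$. Put $\delta=F_1x-x$ and $d=d(x,Fx)$. For small $v\in V$ the group $G_{x,0+}$ fixes $x+v$, so
\begin{equation}\label{local}
c(x+v,F)=\max_{i,\ \xi\in W\omega_i}\big(\la\xi,\delta+(\theta-1)v\ra-\la\omega_i,\lambda\ra\big).
\end{equation}
Call $\xi$ \emph{active} if it attains this maximum at $v=0$. We also record that
\begin{equation}\label{fixed}
\xi\in W\omega_i,\quad\theta\xi=\xi,\quad\la\xi,\delta\ra=\la\omega_i,d\ra\quad\Longrightarrow\quad\la\omega_i,d-\lambda\ra\leq0.
\end{equation}
To see this, take $N>0$ such that $N\omega_i$ is a character. On $R_{N\omega_i}$ we have $\|F-F_1\|_x<\|F_1\|_x$. Moreover $F_1$ preserves the weight line $-N\xi$ and scales it by exactly $\|F_1\|_x$. Hence $\|F^n\|_x=\|F_1\|_x^n$ for all $n$, and $\la\omega_i,d\ra=\la\omega_i,\nu(F)\ra\leq\la\omega_i,\lambda\ra$.

\emph{Step 3: there is $v\in V$ with $\la\alpha,v\ra\leq1$ and $\la\xi,(\theta-1)v\ra\leq-1$ for all active $\xi$.} If not, Farkas' lemma gives a convex combination $\chi$ of active weights and a number $0\leq a<1$ with
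\[\theta^{-1}\chi=\chi-a\alpha,\]
where we take $a=0$ if $\alpha=0$. If $a=0$, put $\tau=1$. If $a>0$, the equality $|\theta^{-1}\chi|=|\chi|$ forces $a=\la\chi,\alpha^\vee\ra$, and we put $\tau=s_\alpha$. In both cases $\theta\tau$ fixes $\chi$.

Write $\chi=w\chi^+$ with $w\in W$ and $\chi^+$ dominant. The element $w^{-1}\theta\tau w\in W\sigma$ fixes $\chi^+$. Hence $\chi^+=\sum e_i\omega_i$ is $\sigma$-invariant, and $\theta\tau$ fixes $\xi_i=w\omega_i$ whenever $e_i>0$.

Let $\psi$ be obtained from the convex combination $\chi$ by replacing each active weight by its dominant conjugate. Then $\psi-\chi^+$ is a non-negative combination of positive roots. Also $\la\chi,\delta\ra=\la\psi,d\ra$ and $\la\psi,d-\lambda\ra=c$. Therefore the inequalities
\[\la\chi,\delta\ra=\sum e_i\la\xi_i,\delta\ra\leq\sum e_i\la\omega_i,d\ra\leq\la\psi,d\ra\]
are equalities, and $\la\xi_i,\delta\ra=\la\omega_i,d\ra$ whenever $e_i>0$. Using the dominance of $\lambda$ and then \eqref{fixed}, we obtain
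\[c\ \leq\ \sum_i e_i\la\omega_i,d-\lambda\ra\ \leq\ c\sum_{\tau\xi_i\neq\xi_i}e_i\ \leq\ ca.\]
The last step is trivial if $\tau=1$. If $\tau=s_\alpha$, it holds because the integers $\la\xi_i,\alpha^\vee\ra=\la\omega_i,w^{-1}\alpha^\vee\ra$ all have the same sign and $\sum e_i\la\xi_i,\alpha^\vee\ra=a>0$. This contradicts $a<1$.

\emph{Step 4.} For $v$ as in Step 3 and small $\varepsilon>0$, formula \eqref{local} gives $c(x+\varepsilon v,F)\leq c-\varepsilon$, while $g\in G_{x+\varepsilon v,c-\varepsilon}$. So $(x+\varepsilon v,F,g)$ is a counterexample, contradicting minimality.
\end{proof}

\subsection{A cross-section}\label{cross}
From now on $E=\Q_p$ and $k=\overline{\mathbb{F}}_p$, except in the proof of Proposition \ref{joint}. Let $\mu$ be any dominant cocharacter. For $t\in O_L$, let $z_i(t)$ be the image of $\left(\begin{smallmatrix}0&-1\\1&t\end{smallmatrix}\right)$ under the homomorphism $\mathrm{SL}_2\to G$ attached to $\alpha_i$. Thus
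\begin{equation}\label{sl2}
z_i(t)=x_{-\alpha_i}(-t)z_i(0)=x_{\alpha_i}(-t^{-1})\,x_{-\alpha_i}(t)\,\alpha_i^\vee(t^{-1}),
\end{equation}
the last expression being valid for $t\neq0$. For $\mathbf t\in O_L^r$ put
\[F(\mathbf t)=z_1(t_1)\cdots z_r(t_r)\,\mu(p)\,\sigma.\]
Parameters congruent modulo $p^m$ give elements of the same coset $K_mF$. This is a form of the loop Steinberg cross-section, whose Newton stratification was studied by Nie \cite{Nie}. We prove what we need, since the points $y_i$ below are used again later.

\begin{lemma}\label{section}
Let $\nu$ be dominant and $\sigma$-invariant, and put $c_i=\la\omega_i,\mu-\nu\ra$. Then $\nu(F(\mathbf t))=\nu$ if and only if $\val(t_i)\geq c_i$ for all $i$, with equality at the breaks of $\nu$.
\end{lemma}
\begin{proof}
Assume the conditions on $\mathbf t$. Write $s_i=s_{\alpha_i}$. The twisted Coxeter element $s_1\cdots s_r\sigma$ has no non-zero fixed vector, so there is $y_0\in V$ with $F(\mathbf 0)y_0=y_0+\nu$. Put $y_{r+1}=\mu+\sigma y_0$ and $y_i=s_iy_{i+1}$ for $1\leq i\leq r$, so that $y_1=y_0+\nu$. Pairing $y_{r+1}-y_1$ with $\omega_i$ gives
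\begin{equation}\label{yi}
y_i=y_{i+1}-c_i\alpha_i^\vee,\qquad\la\alpha_i,y_i\ra=-c_i.
\end{equation}
So $x_{-\alpha_i}(-t_i)$ fixes $y_i$, and $z_i(t_i)y_{i+1}=y_i$. Hence $F(\mathbf t)y_0=y_0+\nu$ and $\nu(F(\mathbf t))\leq\nu$.

Let $i$ be a break and $\chi=N\omega_i$ a character. On $R_\chi$, the operator $F(\mathbf t)$ has norm $p^{\la\chi,\nu\ra}$ at $y_0$, and its composite with the projection away from the lowest weight line has smaller norm. Its matrix coefficient on that line is $t_i^Np^{-\la\chi,\mu\ra}$, of absolute value $p^{\la\chi,\nu\ra}$. So this number is also its spectral radius. By \eqref{breaks}, $\nu(F(\mathbf t))=\nu$.

For the converse it suffices to show that every $\mathbf t$ satisfies the conditions for some $\nu$. Minimize $\sum\la\omega_i,\nu\ra$ among the dominant $\sigma$-invariant $\nu$ with $\la\omega_i,\mu-\nu\ra\leq\val(t_i)$ for all $i$. Equality holds at each break $i$. Otherwise we could subtract from $\nu$ a small multiple of the orbit average $\bar\alpha_i^\vee$ of $\alpha_i^\vee$.
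\end{proof}

\subsection{The level of a Newton stratum}\label{strata}
Fix $[b]\in B(G,\mu)$ with Newton point $\nu$, and write $c_i=c_i(b)$ and $c=c(b)$. Let $\mathcal{N}$ (resp. $\mathcal{N}^{\leq}$) be the set of $F\in K\mu(p)K\sigma$ with $\nu(F)=\nu$ (resp. $\nu(F)\leq\nu$). Define $\mathbf t^0$ by $t_i^0=p^{c_i}$ at the breaks and $t_i^0=0$ elsewhere. Then $F(\mathbf t^0)\in\mathcal{N}$.

\begin{theorem}\label{localA}
We have $K_m\mathcal{N}^{\leq}=\mathcal{N}^{\leq}$ if and only if $m\geq c$. We have $K_m\mathcal{N}=\mathcal{N}$ if and only if $m\geq c$ and $m>c_i$ at all breaks.
\end{theorem}
\begin{proof}
If $m\geq c$, Theorem \ref{mazur} with $x=o$ and $\lambda=\nu$ shows that $\mathcal{N}^{\leq}$ is stable. Suppose also that $m>c_i$ at all breaks, and that $\nu(gF)\neq\nu$ for some $F\in\mathcal{N}$ and $g\in K_m$. By \eqref{breaks}, there is a break $i$ such that $\nu(gF)\leq\lambda:=\nu-\varepsilon\bar\alpha_i^\vee$ for small $\varepsilon>0$. This $\lambda$ is dominant and satisfies $\la\omega_l,\mu-\lambda\ra\leq m$ for all $l$. Theorem \ref{mazur}, applied to $gF$ and $g^{-1}$, gives $\nu\leq\lambda$, which is false.

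For the converses we use Lemma \ref{section}. If $c_i>m$, replacing $t_i^0$ by $p^m$ takes $F(\mathbf t^0)$ out of $\mathcal{N}^{\leq}$. If $c_i=m$ at a break, replacing $t_i^0$ by $0$ takes it out of $\mathcal{N}$.
\end{proof}

\section{Central leaves}

In this section we assume $(*)$, keep the notation of \ref{strata}, and prove the following.

\begin{theorem}\label{localB}
The coset $K_mF$ lies in a single $K$-conjugacy class for every $F\in\mathcal{N}$ if and only if $m\geq\lfloor2c\rfloor$.
\end{theorem}

\subsection{Passing to the Lie algebra}
The group $G$ is a product of Weil restrictions of absolutely simple groups. Replace those of type $A$ by $\mathrm{GL}_n$ or $\mathrm{U}_n$, and the others by their simply connected covers. We obtain $H\to G$ with smooth central kernel $Z_H$ and with $H^{\mathrm{der}}$ simply connected. By $(*)$, $H$ has a representation $\varrho$ over $\Z_p$ whose trace form $(\ ,\ )$ on $\h=\mathrm{Lie}\,H\otimes O_L$ is perfect. One takes standard representations for classical types and adjoint representations otherwise. As in \cite{BR}, the orthogonal projection of $\varrho(h)-1$ to the Lie algebra is a conjugation equivariant morphism $q:H\to\mathrm{Lie}\,H$, which is \'etale at $1$ and satisfies $q(1)=0$. A Frobenius $F$ acts on $H(L)$ and on $\h[1/p]$, and commutes with $q$.

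The next proof compares dimensions of automorphism groups of truncations, an idea taken from \cite{GV}.

\begin{proposition}\label{linearize}
If $p^m\h\subset(1-F')\h$ for all $F'\in K_mF$, then $K_mF$ lies in one $K$-conjugacy class. Conversely, if $K_mF$ lies in one class, then $p^m\h\subset(1-F)\h$.
\end{proposition}
\begin{proof}
Let $H_n\subset H_0=H(O_L)$ be the congruence subgroups. For $n\geq0$ put
\[\Gamma_n=\{h\in H_0:F(h)\in H_nh\},\qquad\Gamma_n'=\{X\in\h:FX-X\in p^n\h\}.\]
Modulo a large power of $p$ these are perfect algebraic groups, and $q$ is still \'etale at $1$. We have $\Gamma_0\subset q^{-1}(\Gamma_0')$. Both sides are perfectly smooth at $1$, and they have the same codimension by the Cartan decomposition. So they agree near $1$. Since $q$ is unramified at $1$, the congruences $F(h)\equiv h$ and $q(F(h))\equiv q(h)$ modulo $p^n$ are equivalent for $h$ in a Zariski neighborhood of $1$ in $\Gamma_0$. Thus $\Gamma_n$ and $\Gamma_n'$ have the same codimension for every $n$.

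For $n\geq m$, the group $\Gamma_m$ acts on $H_m/H_n$ by $g\mapsto hgF(h)^{-1}$, and the stabilizer of $1$ is $\Gamma_n$. Likewise $1-F$ embeds $\Gamma'_m/\Gamma'_n$ in $p^m\h/p^n\h$. So the orbit of $1$ is dense if and only if $p^m\h\subset(1-F)\h+p^n\h$. The same criterion, with $gF$ in place of $F$, applies to the orbit of any $g$.

Under the first hypothesis all orbits are dense, so there is only one, for every $n$. For large $n$ the coset $K_nF$ lies in one class \cite{Va1}. Since $H_m\to K_m$ is onto, the first assertion follows.

Suppose conversely that $K_mF$ lies in one class. Then for each $g\in H_m$ there is $h\in H_0$ with $hgF(h)^{-1}\in Z_H(O_L)$. By Lang's theorem for $Z_H^\circ$, this central element can be taken from a fixed finite set. So there are finitely many orbits, and the orbit of some $g$ is dense. As $gF$ is $K$-conjugate to $F$, we get $p^m\h\subset(1-F)\h+p^n\h$ for all $n$. Finally, $p^n\h\subset(1-F)\h$ for large $n$ by Lemma \ref{torsion}(1) below.
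\end{proof}

Write $Y=Y_++Y_0+Y_-$ for the decomposition of $\h[1/p]$ into the parts of positive, zero and negative slope for $F$. The next lemma expresses our linear condition through the level torsion of \cite{Va3,LNV}.

\begin{lemma}\label{torsion}
\begin{enumerate}
\item Suppose that $F^nY_+$, $F^{\pm n}Y_0$ and $F^{-n}Y_-$ lie in $\h$ for all $Y\in p^m\h$ and $n\geq0$. Then $p^m\h\subset(1-F)\h$.
\item If $p^m\h\subset(1-F)\h$, then $F^nY_0\in\h$ for all $Y\in p^m\h$ and $n\geq 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $S(Y)=\sum_{n\geq0}F^nY_+-\sum_{n\geq1}F^{-n}Y_-$, so that $(1-F)S(Y)=Y_++Y_-$. For (1), it remains to apply Lang's theorem to the $O_L$-module spanned by the $F^nY_0$, $n\in\Z$.

For (2), take $N$ so divisible that $F^NY_0\equiv Y_0\bmod p^m\h$. This is possible as $k=\overline{\mathbb{F}}_p$. For $a\in k$ put
\[X(a)=S\big(([a]-[a]^{p^N})Y\big)+\sum_{0\leq n<N}F^n([a]Y_0)=\sum_{n\in\Z}[a]^{p^n}C_n.\]
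Then $(1-F)X(a)\in p^m\h$, so $X(a)\in\h+\ker(1-F)$. This kernel is a finite dimensional $\Q_p$-space and the $X(a)$ are bounded. So they take finitely many values modulo $\h$. If some $C_n$ were not in $\h$, the terms with the highest pole would give a non-zero additive polynomial in a $p$-power root of $a$, which takes infinitely many values. Hence all $C_n\in\h$.

When $n$ and $N-n$ are large, $C_n\equiv F^nY_0\bmod\h$. Since $F^nY_0\bmod\h$ is periodic in $n$ and $N$ can be arbitrarily large, we are done.
\end{proof}

\subsection{Independent perturbations}
Let $F\in\mathcal{N}$. Conjugate the pair $(o,F)$ to a pair $(x,b\sigma)$ with $b\in M(L)$ decent. In this subsection and the next, $F$ denotes $b\sigma$ and $\h$ the lattice attached to $x$. For a sufficiently divisible $f$, the group $G$ splits over $\Q_{p^f}$, both $b$ and $x$ are defined over $\Q_{p^f}$, and $F^f=(f\nu)(p)\sigma^f$. Put $x_n=F^nx$, so that $x_{n+f}=(f\nu)(p)x_n$.

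Fix a rational number $s>c$. Choose $\Omega=L(p^{1/e})$ whose value group contains $s$ and some $s_0$ with $c<s_0<s$. Let $\Sigma_s$ be the set of ordered products $\gamma_0\gamma_1\cdots\gamma_n$ with $n\geq0$ and $\gamma_j\in G(\Omega)_{x_j,s}$.

\begin{proposition}\label{joint}
The set $\Sigma_s$ lies in the open cell $UMU^-$, and the $M$-components of its elements generate a bounded subgroup of $M(\Omega)$.
\end{proposition}
\begin{proof}
Fix a dominant character $\chi$, and let $D$ be the operator $p^{f\la\chi,\nu\ra}(f\nu)(p)$ on $R_\chi$. We claim that there is a constant $C$ such that
\begin{equation}\label{words}
\|\gamma_0\cdots\gamma_{fN-1}D^N\|\leq C\qquad\text{for all $N$ and all }\gamma_j\in G(\Omega)_{x_j,s_0}.
\end{equation}
Root groups and cocharacters give a parametrization $g(\boldsymbol\tau)$ of $G_{x,s_0}$ by a closed unit polydisc, defined over $\Q_{p^f}(p^{1/e})$. Multiply by suitable powers of the units $1+p^{s_0}\tau$, where $\tau$ runs through the torus coordinates. The matrix entries of $g(\boldsymbol\tau)$ in $R_\chi$ and in its finitely many Galois conjugates then become polynomials. Choose $f'\equiv1\bmod f$ such that $Q=p^{f'}$ exceeds their degrees.

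We apply Theorem \ref{mazur} over $E=\Q_Q(p^{1/e})$, with Frobenius $\sigma'$, and with a residue field containing independent variables $\bar{\boldsymbol\tau}$ over $k$. The element $F'=b\sigma'$ has Newton point $\nu$ and satisfies $F'^nx=x_n$. Also $\sigma'$ acts on the roots as $\sigma$ does. So for $g=g([\bar{\boldsymbol\tau}])$ we get $\nu(gF')\leq\nu$. By \eqref{drift}, the bound \eqref{words} holds for $\gamma_j=F'^j(g)$.

Here $\gamma_j$ has coordinates $[\bar{\boldsymbol\tau}]^{Q^j}$. By the choice of $Q$, this substitution sends distinct monomials to distinct monomials. So the norm we have bounded is the Gauss norm in independent coordinates for the $\gamma_j$. This proves \eqref{words}.

As $N\to\infty$, the powers $D^N$ converge to the projector $\pi$ onto the irreducible $M$-subrepresentation of lowest weight $-\chi$. For $\gamma^{(1)},\dots,\gamma^{(l)}\in\Sigma_{s_0}$ and $N$ large, the product $D^N\gamma^{(1)}D^N\cdots\gamma^{(l)}D^N$ has the form in \eqref{words}. Hence the operators $\pi\gamma\pi$, $\gamma\in\Sigma_{s_0}$, generate a bounded semigroup.

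If $\chi$ is a character of $M$, then $\pi\gamma\pi$ is a scalar, so it has absolute value at most $1$. It is analytic in the coordinates and equals $1$ at the origin. Therefore it is a unit on the smaller polydiscs defining $\Sigma_s$. Taking $\chi$ positive on the coroots of $U$ shows that these polydiscs lie in $UMU^-$. There $\pi\gamma\pi$ is the action of the $M$-component of $\gamma$.

Letting $\chi$ run through generators of the dominant characters, we find that the $M$-components generate a bounded semigroup in a faithful representation of $M$. All characters of $M$ have absolute value $1$ on this semigroup, so it generates a bounded group.
\end{proof}

\subsection{A Cauchy estimate and the upper bound}
Let $\KK$ be the completion of the fraction field of $\Omega\la a,a'\ra$ for the Gauss norm. The derivations $\partial=\partial/\partial a$ and $\partial'=\partial/\partial a'$ do not increase absolute values. For $g,h\in H(\KK)$ put
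\[\kappa(g,h)=(g^{-1}\partial'g,\ \partial h\cdot h^{-1})\in\KK.\]
By invariance of the form, $\kappa(g,h)+\kappa(gh,h')=\kappa(g,hh')+\kappa(h,h')$. This is the cocycle of the Polyakov-Wiegmann formula \cite{PW}. We use the letters $T,M,U,U^-$ also for the corresponding subgroups of $H$.

\begin{lemma}\label{split}
There is a map $\varphi:H(\KK)\to\KK/O_\KK$, vanishing on all Borel subgroups containing $T$, such that $\varphi(gh)=\varphi(g)+\varphi(h)+\kappa(g,h)$.
\end{lemma}
\begin{proof}
We must split the central extension $H(\KK)\times\KK/O_\KK$ defined by $\kappa$. Write $\tilde g=(g,0)$ and $n_\alpha(t)=x_\alpha(t)x_{-\alpha}(-t^{-1})x_\alpha(t)$. We make three observations.

(i) On a Borel subgroup containing $T$, the cocycle is an integral combination of terms $(\partial't/t)(\partial t'/t')$ with $t,t'\in\KK^\times$. These lie in $O_\KK$, so $g\mapsto\tilde g$ is a homomorphism there.

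(ii) We have $\kappa(g,h)=0$ if $g$ or $h$ lies in $H(\Omega)$.

(iii) We have $\tilde x_\alpha(t)\tilde x_{-\alpha}(-t^{-1})\tilde x_\alpha(t)=\tilde n_\alpha(t)$. Indeed, the second coordinate of the product is $P(t)\,\partial t\,\partial't$ for a Laurent polynomial $P$ over $O_L$. It is unchanged under conjugation by constant elements of $T$, so $P$ is a multiple of $t^{-2}$.

By \cite{St} section 6, $H^{\mathrm{der}}(\KK)$ is presented by the $x_\alpha(t)$ subject to four families of relations: additivity, the commutator formulas, the formula $n_\alpha(t)x_\alpha(t')n_\alpha(t)^{-1}=x_{-\alpha}(-t^{-2}t')$, and multiplicativity of $\alpha^\vee(t)=n_\alpha(t)n_\alpha(1)^{-1}$. The first two lift by (i). By (ii) and (iii), the word defining $\alpha^\vee(t)$ lifts to $(\alpha^\vee(t),0)$. The last two then lift by (i) and (ii).

By (i), the resulting splitting over $H^{\mathrm{der}}(\KK)$ is $T(\KK)$-equivariant and agrees with $t\mapsto\tilde t$ on $T\cap H^{\mathrm{der}}$. So it extends to $H(\KK)=T(\KK)H^{\mathrm{der}}(\KK)$.
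\end{proof}

\begin{proposition}\label{cauchy}
For $Y,Z\in\h$ and $n\geq0$, both $(Z,F^nY_0)$ and $(Z,F^nY_+)$ have valuation at least $-2c$.
\end{proposition}
\begin{proof}
Choose analytic maps $A(a)$ and $A'(a')$ from the closed unit disc to $H_{x_n,s}$ and $H_{x_0,s}$ respectively, with value $1$ and derivatives $p^sF^nY$ and $p^sZ$ at the origin. By Proposition \ref{joint} and its proof, we can write
\[A'A=uzu^-\]
with $u,z,u^-$ analytic maps from the bidisc to $U,M,U^-$. The values of $z$ on $O_\Omega^2$ generate a bounded group, since characters of $H$ take unit values on them. So they fix a point $y$ of the extended building of $M(\Omega)$. As $k$ is infinite, $z$ extends to the smooth model of the fixer of $y$. Since $z(0,0)=1$, it lies in the parahoric subgroup $M(\KK)_{y,0}$.

On this parahoric subgroup, logarithmic derivatives lie in the Lie lattice of $y$, on which the form is integral. So $\varphi$ is a homomorphism there. It is also a homomorphism on $H(\ker\partial)$ and on $H(\ker\partial')$, where $\kappa=0$. It vanishes on these two groups, because it vanishes on their generators. In particular $\varphi(A)=\varphi(A')=0$, and $\varphi$ is invariant under conjugation by $H(\Omega)$. The parahoric is generated by elements of $H(\Omega)$-conjugates of $T$ and of root groups. Hence $\varphi(z)=0$.

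Now $\kappa(z,u^-)=0$, so computing $\varphi(A'A)$ in two ways gives
\[\kappa(A',A)-\kappa(u,zu^-)\in O_\KK.\]
The left side is analytic on the bidisc, so its value at the origin is integral. The Lie algebras of $U,M,U^-$ are the parts of positive, zero and negative slope. That value is therefore
\[p^{2s}\big((Z,F^nY)-(Z_+,F^nY_-)\big)=p^{2s}(Z,F^nY_++F^nY_0).\]
Moreover $p^{2s}(Z,F^nY_0)$ is integral, being the pairing of the two partial derivatives of $z$ at the origin. Now let $s$ decrease to $c$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{localB}]
Let $m\geq\max(1,\lfloor2c\rfloor)$. Then $m>c$, so $K_m\mathcal{N}=\mathcal{N}$ by Theorem \ref{localA}. The identity $(Z,F^{-n}Y)=\sigma^{-n}(F^nZ,Y)$ extends Proposition \ref{cauchy} to $F^{-n}Y_0$ and $F^{-n}Y_-$. All these pairings lie in $L$, so their valuations are at least $-\lfloor2c\rfloor$. As the form is perfect, Lemma \ref{torsion}(1) applies to every element of $\mathcal{N}$. We conclude by Proposition \ref{linearize}.
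\end{proof}

\subsection{The lower bound}
We return to $x=o$. By Proposition \ref{linearize} and Lemma \ref{torsion}(2), necessity in Theorem \ref{localB} follows from the next statement.

\begin{proposition}
There are $F\in\mathcal{N}$, $Y\in\h$ and $n\geq0$ such that $\Theta=(Y,F^nY_0)=(Y_0,F^nY_0)$ has valuation at most $-\lfloor2c\rfloor$.
\end{proposition}
\begin{proof}
Let $\mathbf t$ satisfy the conditions of Lemma \ref{section}. All depths below are taken at the point $y=y_1$ from its proof. Define $F_M(\mathbf t)\in M(L)\sigma$ by replacing $z_i(t_i)$ in $F(\mathbf t)$ by $\alpha_i^\vee(t_i^{-1})$ at each break. Then $F_M(\mathbf t)y=y+\nu$, so $F_M(\mathbf t)$ preserves depth on $\m=\mathrm{Lie}\,M$.

For distinct breaks $i$ and $l$, the $M$-conjugates of the root groups of $\alpha_i$ and $-\alpha_l$ commute, since no root has coefficients of both signs. Hence \eqref{sl2} and \eqref{yi} give $F(\mathbf t)=uu^-F_M(\mathbf t)$ with $u\in U\cap G_{y,0}$ and $u^-\in U^-\cap G_{y,0}$. By Lemma \ref{contract},
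\[F(\mathbf t)=hF_M(\mathbf t)h^{-1},\qquad h\in uG_{y,0+}.\]
Put $Y^i=\frac{\partial F}{\partial t_i}F^{-1}\in\h$ and $X^i=\frac{\partial F_M}{\partial t_i}F_M^{-1}\in\m$, computed with the evident lifts of the $z_i$ to $H$. Both have depth $-c_i$ by \eqref{yi}. The $\m$-component of $\Ad(u^{-1})Y^i$ is $X^i$. So that of $\Ad(h^{-1})Y^i$ is $X^i$ up to terms of greater depth.

Choose $i$ with $c_i=c$, and take $Y=Y^i$. For $F=F(\mathbf t)$ we get
\begin{equation}\label{lead}
\Theta\equiv(X^i,F_M(\mathbf t)^nX^i)\quad\text{modulo elements of valuation}>-2c.
\end{equation}
If $i$ is a break, then $X^i$ is $\pm t_i^{-1}$ times a coroot vector. As $p>2$, taking $n=0$ gives $\val(\Theta)=-2c$.

Suppose that $i$ is not a break. Unless stated otherwise we now take $\mathbf t=\mathbf t^0$, and we write $F_M=F_M(\mathbf t^0)$. This element normalizes $T$. Its linear part $\theta$ is a twisted Coxeter element of $M$, so every $\theta$-orbit of roots of $M$ sums to zero. If $l$ is not a break, $X^l$ is a root vector, for a root $\beta_l$ say. The $\beta_l$ are exactly the negative roots of $M$ made positive by $\theta^{-1}$, so every orbit contains one of them.

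Some $\theta^n\beta_i$ has negative inner product with $\beta_i$. If $\theta^n\beta_i=-\beta_i$, then \eqref{lead} gives $\val(\Theta)=-2c$. Otherwise
\[\beta_i+\theta^j\beta_l+\theta^n\beta_i=0\]
for some $l$ and $j$. Adding multiples of the order of $\theta$, we may assume $0<j<n$. Put $\varepsilon=\lceil c_l\rceil-c_l\in[0,1)$. Structure constants are units by $(*)$, so
\[\Lambda=\big(X^i,\ [\,p^{\lceil c_l\rceil}F_M^jX^l,\ F_M^nX^i\,]\big)\]
has valuation $-2c+\varepsilon$. This is an integer, and so equals $-\lfloor2c\rfloor$. Let $\mathbf t$ be obtained from $\mathbf t^0$ by setting $t_l=p^{\lceil c_l\rceil}[a]$ with $a\in k$. Then $F(\mathbf t)\in\mathcal{N}$.

\emph{Case $\varepsilon=0$.} We use \eqref{lead} at $\mathbf t$. After a cyclic shift of the factors of $F_M(\mathbf t)$, the vector $X^i$ becomes independent of $a$. So the right side is a polynomial in $[a],[a]^p,\dots,[a]^{p^n}$, in which each variable enters through at most one factor $z_l$. Its degree in each variable is at most $2$ (at most $3$ for $G_2$), which is less than $p$. Distinct monomials thus give distinct powers of $a$. The coefficient of $[a]^{p^j}$ is $\Lambda$, so $\val(\Theta)=-2c$ for general $a$.

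\emph{Case $\varepsilon>0$.} We keep $Y$ and $h$ as they are at $\mathbf t^0$. Then $h^{-1}F(\mathbf t)h=gF_M$, where $g\in G_{y,\varepsilon}$ has leading term $p^{\lceil c_l\rceil}[a]\Ad(h^{-1})Y^l$. By Lemma \ref{contract}, $gF_M=h'(zF_M)h'^{-1}$ with $z\in M\cap G_{y,\varepsilon}$ and $h'\in G_{y,\varepsilon}$. The leading term of $z$ is $p^{\lceil c_l\rceil}[a]X^l$, and that of $h'$ is linear in $[a]$. Expanding to first order, we find
\[\Theta(a)-\Theta(0)\equiv\sum_{0\leq j'\leq n}\Lambda_{j'}[a]^{p^{j'}}\quad\text{modulo elements of valuation}>-2c+\varepsilon.\]
The element $h'$ contributes only to $\Lambda_0$ and $\Lambda_n$, and $\Lambda_j=\Lambda$. So for general $a$, one of $\Theta(a)$ and $\Theta(0)$ has valuation at most $-\lfloor2c\rfloor$.
\end{proof}

\section{Applications to Shimura varieties}

\subsection{Proofs of the main theorems}
Newton strata, level $m$ strata and central leaves are pulled back along the map from $\ES_0(k)$ to the set $C(G,\mu)$ of $K$-$\sigma$-conjugacy classes in $K\mu(p)K$. This map is surjective. For abelian type and $p>2$, that is \cite{SZ} Theorem C. In all our cases it follows from \cite{MY}, where the maps to the stacks of truncated apertures are shown to be smooth and surjective. Passing from the group used there to the adjoint group preserves surjectivity, by Lang's theorem for $T$.

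The closure of $\ES_0^b$ is the preimage of $\mathcal{N}^{\leq}$. For abelian type this is \cite{SZ} Theorem A. In general it follows from the smoothness just quoted and the closure relations for Newton strata in $K\mu(p)K$ \cite{MV}. Hence Theorems \ref{A} and \ref{B} follow from Theorems \ref{localA} and \ref{localB}.

For the basic class we have $\nu=0$, so $c(b)=\depth(G,\mu)$. For every class we have $c_i(b)\leq\la\omega_i,\mu\ra$, with strict inequality at the breaks. Theorem \ref{C} follows. \qed

\subsection{Examples}

\begin{example}
Consider a quaternionic Shimura variety as in \cite{SZ}. At each prime $\mathfrak p\mid p$ of the totally real field, let $a_{\mathfrak p}$ be the number of non-trivial factors of $\mu$. The Newton point at $\mathfrak p$, multiplied by the local degree, is a pair $\lambda_1\geq\lambda_2$ with sum $a_{\mathfrak p}$, and the corresponding $c_i(b)$ is $\lambda_2$. So for $p>2$, the central leaves in $\ES_0^b$ are level $m$ strata exactly when $m\geq2\lambda_2$ at every $\mathfrak p$.
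\end{example}

\begin{example}
The table gives the least $m$ in the two parts of Theorem \ref{C}. The last column assumes $(*)$.
\[\renewcommand{\arraystretch}{1.15}
\begin{array}{l|c|c}
\text{type}&\text{Newton strata}&\text{central leaves}\\\hline
\mathrm{U}(a,b),\ p\text{ split}&\lceil ab/(a+b)\rceil&\lfloor2ab/(a+b)\rfloor\\
\mathrm{U}(a,b),\ p\text{ inert},\ 1\leq a<b&a&2a\\
\mathrm{U}(a,a),\ p\text{ inert},\ a\geq2&a-1&2a-2\\
\text{Siegel of genus }g&\lceil g/2\rceil&g\\
\mathrm{SO}(n,2),\ n\geq3&1&2\\
\mathrm{SO}^*(2n),\ n\geq4,\ \text{split at }p&\lceil n/2\rceil-1&n-2\\
\mathrm{SO}^*(2n),\ n\geq4,\ \text{non-split at }p&\lfloor n/2\rfloor&n-1\\
E_6,\ \text{split at }p&2&4\\
E_6,\ \text{non-split at }p&3&6\\
E_7&3&6
\end{array}\]
The first row recovers \cite{NV2,LNV}, and the Siegel row agrees with \cite{NV1,NV2}. The row $\mathrm{SO}(n,2)$ completes the description in section 7 of \cite{SZ}: level $1$ determines the non-basic leaves, and level $2$ determines the basic ones.
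\end{example}

\end{document}
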